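\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}

\newcommand\C{{\mathbb{C}}}
\newcommand\F{{\mathbb{F}}}
\newcommand\Z{{\mathbb{Z}}}
\newcommand\Q{{\mathbb{Q}}}
\newcommand\SL{{\mathrm{SL}}}
\newcommand\GL{{\mathrm{GL}}}
\newcommand\SU{{\mathrm{SU}}}
\newcommand\GU{{\mathrm{GU}}}
\newcommand\Sp{{\mathrm{Sp}}}
\newcommand\Spin{{\mathrm{Spin}}}
\newcommand\irr{{\mathrm{Irr}}}
\newcommand\Ind{{\mathrm{Ind}}}
\newcommand\reg{{\mathrm{reg}}}
\newcommand\softoh{{\widetilde{O}}}

\title{Generalized DFTs for the classical groups\\ in almost linear bit complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every finite classical group $G$ has a unitary generalized
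Discrete Fourier Transform (DFT) that can be computed to $b$ bits of
precision with $O((|G|b)^{1+\epsilon})$ bit operations, for all
$\epsilon>0$. This covers the linear, unitary, orthogonal and symplectic
groups, in every dimension and over every finite field. The exponent is
optimal, and no assumption is made about the exponent $\omega$ of matrix
multiplication. The algorithms of Hsu and Umans, and of Umans, have
exponent $\omega/2$.

The same bound holds for all finite simple groups outside the exceptional
families of Lie type. For an arbitrary finite group it holds with an extra
factor $s^{\omega/2-1}$, where $s$ is the largest order of a simple section
of exceptional Lie type. The algorithms are non-uniform and choose the bases
of the representations. They are Boolean circuits, because one step works
$p$-adically on the bits of its input.
\end{abstract}

\section{Introduction}

Choose a matrix representation in each equivalence class of irreducible
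representations of a finite group $G$, and call the resulting set $\irr(G)$.
The associated generalized DFT is the algebra isomorphism
\[f=\sum_{g\in G}f_g\,g\ \longmapsto\ \bigoplus_{\rho\in\irr(G)}\sum_{g\in G}f_g\,\rho(g).\]
A long-standing goal is to compute such a map with exponent one, that is, at
cost $|G|^{1+o(1)}$. Hsu and Umans \cite{HU} reached exponent $\omega/2$ for
the groups of Lie type, and Umans \cite{U} extended this to all finite
groups. Both papers ask whether the dependence on $\omega$ can be removed.
Recent preprints prove $\omega\le 9/4$ \cite{OA1} and claim a matching lower
bound \cite{OA2}. If that claim holds, these algorithms cannot go below
exponent $9/8$.

We remove the dependence on $\omega$ for the classical groups, with cost
measured in bit operations. Our results are as follows.
\begin{itemize}
\item Every classical group has exponent one. This includes the general,
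special and projective versions of the linear, unitary, orthogonal and
symplectic groups, uniformly in the dimension and the field (Corollary
\ref{cor:classical}).
\item Every finite simple group that is not of exceptional Lie type has
exponent one (also Corollary \ref{cor:classical}).
\item Every finite group has a DFT that takes
$O(|G|^{1+\epsilon}s(G)^{\omega/2-1}b^{1+\epsilon})$ bit operations at
precision $b$ (Theorem \ref{thm:all}). Here $s(G)$ is the largest order of a
simple group of exceptional Lie type that is a quotient of a subgroup of
$G$, and $s(G)=1$ if there is none.
\end{itemize}
The exceptional types are $G_2$, $F_4$, $E_6$, $E_7$, $E_8$, ${}^2E_6$,
${}^3D_4$, ${}^2B_2$, ${}^2G_2$ and ${}^2F_4$.

These results fall short of the full goal in two ways. They give no
improvement for the exceptional simple groups themselves. They also do not
give exact arithmetic circuits over $\C$ in prescribed bases, which is the
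setting of \cite{HU,U}.

\paragraph{The main idea.}
Take a chain of subgroups such as $\GL_m>\GL_{m-1}>\cdots>1$. Multiplying on
both sides by the central idempotents of all these groups cuts $\C[G]$ into
blocks of bounded dimension. The component of $f$ in a block is determined
by a few random linear measurements. If each idempotent is replaced by a
conjugacy class sum, the measurements become the product of $f$ with a
matrix whose entries count solutions of polynomial equations over $\F_q$.
Abelian DFTs on maximal tori then lead from class sums back to idempotents.
See Theorem \ref{thm:main}.

The counting matrix is dense, but its entries are small integers. It is
therefore enough to apply it modulo a power of the characteristic $p$ of
$\F_q$. Modulo that power it has a recursive structure, and it can be
applied in almost linear time (Theorem \ref{thm:count}). This step takes the
place of fast matrix multiplication.

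\subsection{Past and related work}

Chapter 13 of \cite{BCS} covers the early results. These include the
single subgroup recursion of Beth and Clausen, Baum's algorithm for
supersolvable groups, and Clausen's algorithm for symmetric groups. The
separation of variables method of Maslen and Rockmore \cite{MR} gives bounds
of the form $q^{O(m)}|G|$ for classical groups of dimension $m$. We use
their method when $m$ is large, so the difficulty lies in fixed $m$ and
growing $q$. The closest recent work is the preprint \cite{QL}, which gives
quasi-linear transforms for solvable groups and for $\SL_2(\F_q)$. Figure
\ref{fig:previous} collects these bounds.

\begin{figure}[t]
\begin{center}
\begin{tabular}{|l|l|l|}
\hline
Groups & Exponent & Reference\\
\hline
classical, of dimension $m$ & $1+O(1/m)$ & \cite{MR}\\
Lie type & $\omega/2$ & \cite{HU}\\
all finite groups & $\omega/2$ & \cite{U}\\
solvable groups, $\SL_2(\F_q)$ & $1$ & \cite{QL}\\
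\hline
all classical groups & $1$ & Corollary \ref{cor:classical}\\
\hline
\end{tabular}
\end{center}
\caption{Exponents for generalized DFTs. The first four rows count
arithmetic operations, and the last counts bit operations.}
\label{fig:previous}
\end{figure}

Several ingredients come from elsewhere. Section \ref{sec:count} adapts
$p$-adic point counting in the style of Dwork, Lauder and Wan \cite{LW}, and
especially Harvey \cite{Harvey}. From Harvey we take the use of powers of
the defining polynomial and the deformation to a diagonal form. We combine
these with the divide and conquer method for matrices defined by recurrences
\cite{DHR,DGPRR}, and with isolation in the manner of \cite{VV}. Our bases
are a coarse form of Gelfand--Tsetlin bases. Bounded multiplicities for
spherical spaces over finite fields were studied by Aizenbud and Avni
\cite{AA} and by Shechter; we prove the cases that we need directly. Section
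\ref{sec:normal} is an algorithmic form of Clifford theory, whose use in
DFTs goes back to Beth and to Rockmore \cite{Rock}.

\subsection{Notation and preliminaries}

All representations are complex and unitary. A Boolean circuit computes a
DFT {\em at precision $b$} if it takes coefficients $|f_g|\le1$, given with
$b$ bits after the binary point, and returns every output to within
$2^{-b}$. Its size is the number of {\em bit operations}. The bases we
choose do not depend on $b$. As in \cite{HU}, the cost of constructing
circuits is not counted.

When a field $\F_q$ is present, {\em bounded} means bounded independently of
$q$. Implied constants may depend on such bounds and on $\epsilon$. In the
final results they depend on $\epsilon$ alone. The notation $\softoh$ hides
polylogarithmic factors, and $[u^\mu]P$ is the coefficient of $u^\mu$ in
$P$.

An {\em algebraic set} is a subset of $\F_q^k$, with $k$ bounded, defined by
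a bounded number of polynomial equations of bounded degree. The coefficients
are arbitrary. A {\em counting matrix} is a matrix of the form
\[K(x,y)=\#\{z:(x,y,z)\in Z\}\qquad(x\in X,\ y\in Y),\]
where $X,Y,Z$ are algebraic sets. It has {\em dimension $n$}, for an integer
$n\ge1$, if $|X|$ and $|Y|$ are $O(q^n)$.

We first describe our algorithms as exact {\em circuits} over $\C$. An
addition or a multiplication by a constant has {\em cost} $1$. A {\em
counting gate} multiplies a vector by a counting matrix of dimension $n$,
and has cost $q^n$. A circuit without counting gates is {\em linear}. The
DFT of an abelian group $A$ has a linear circuit of cost $O(|A|\log|A|)$
\cite{BCS}.

Every circuit that we build for a group of order $N$ has depth
$(\log N)^{O(1)}$ and constants of modulus at most $N^{O(1)}$. This is clear
from the constructions, except at two places where we point it out.

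Finally, we need a variant of the DFT. Let $\gamma$ be an automorphism of
$G$. For $\sigma\in\irr(G)$, let $\gamma\sigma\in\irr(G)$ be equivalent to
$\sigma\circ\gamma^{-1}$. There is a unitary matrix $T_\sigma$, unique up to
a scalar, such that
\[(\gamma\sigma)(\gamma(f))\,T_\sigma=T_\sigma\,\sigma(f)\qquad\text{for all }f\in\C[G].\]
The {\em $\gamma$-DFT} is the map
$f\mapsto\bigoplus_\sigma(\gamma\sigma)(f)\,T_\sigma$. For $\gamma=1$ we take
$T_\sigma=I$ and recover the DFT.

\section{Multiplication by counting matrices}
\label{sec:count}

Here we justify the cost assigned to a counting gate. In this section $x$
and $y$ are $n$-tuples of variables and $z$ is a $k$-tuple, with $n$ and $k$
bounded. The core task is the following. For a fixed polynomial $Q(x,y,z)$
and a fixed exponent vector $\delta$, compute
\begin{equation}
\label{eq:core}
(F_\beta)_\beta\ \longmapsto\ \sum_\beta F_\beta\,[y^\beta z^\delta]Q.
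\end{equation}
The output is a polynomial in $x$. The first lemma is suited to small
characteristic.

\begin{lemma}
\label{lem:small}
Let $q=p^a$ and $Q=\prod_{i<a}Q_i(x^{p^i},y^{p^i},z^{p^i})$, where the $Q_i$
are polynomials of degree at most $E\ge2$ over a commutative ring. Then
(\ref{eq:core}) takes $a\,q^nE^{O(1)}$ ring operations.
\end{lemma}
\begin{proof}
We want the coefficient of $y^0z^\delta$ in $Q\sum_\beta F_\beta y^{-\beta}$,
where the entries of $\beta$ are at most $Eq$. Start from the sum and
multiply by the factors of $Q$ in the order $i=0,1,\ldots$. After factor
$i$, discard the monomials whose exponent in $(y,z)$ is not congruent to
$(0,\delta)$ modulo $p^{i+1}$. The later factors do not change this residue,
so the answer is unaffected.

In the surviving monomials each $x$-exponent takes $O(Ep^i)$ values, each
$y$-exponent takes $O(Eq/p^{i+1})$ values, and each $z$-exponent takes
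$O(E)$ values. So there are at most $q^nE^{O(1)}$ of them. The next factor
has $E^{O(1)}$ terms, and we multiply by it directly.
\end{proof}

The second lemma handles prime fields.

\begin{lemma}
\label{lem:large}
Let $p$ be a prime, let $P\in\Z[x,y,z]$ have bounded degree, and let $Q=P^e$
with $e=O(p)$. For bounded $m$, the map (\ref{eq:core}) can be computed
modulo $p^m$ with $\softoh(p^n)$ bit operations.
\end{lemma}
\begin{proof}
Write $c_\beta=[y^\beta z^\delta]P^e\in\Z[x]$. The index $\beta$ ranges over
a cube whose side is a power of two and is $O(p)$. We split it recursively
into dyadic cubes. We will express all the $c_\beta$ in a cube of side $L$
through a bounded number of them, with coefficients of degree $O(L)$.

\smallskip\noindent{\em A deformation.}
Let $u=(y,z,w)$, where $w$ is a new variable. Fix a bounded $D>\deg(wP)$,
and set
\[\Phi=wP+t\sum_iu_i^D,\qquad \Lambda(h)=e!\,[u^0](h\exp\Phi)\]
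for Laurent polynomials $h$ in $u$ over $\Q(x)$. Put
$h_\beta=y^{-\beta}z^{-\delta}w^{-e}$. Then $\Lambda(h_\beta)$ is a
polynomial in $x$ and $t$ over $\Q$, and it equals $c_\beta$ at $t=0$. We
fix $t$ to be a power of $p$ so large that, for all $\beta$ in our range,
$\Lambda(h_\beta)$ has $p$-integral coefficients and
\begin{equation}
\label{eq:congruent}
\Lambda(h_\beta)\equiv c_\beta\pmod{p^m}.
\end{equation}

Let $\nabla_i=u_i\partial_i+u_i(\partial_i\Phi)$. These operators are the
conjugates of the $u_i\partial_i$ by $\exp\Phi$. Hence they commute, and
$\Lambda\circ\nabla_i=0$. Moreover $\nabla_i$ is multiplication by
$tDu_i^D$, plus an operator that raises the total degree in $u$ by less than
$D$.

\smallskip\noindent{\em A space of bounded dimension for each cube.}
Let $B$ be a cube of side $L$ whose largest corner is $\beta_B$. Define
\[W_B=h_{\beta_B}\,\Q(x)[u],\qquad \overline W_B=W_B\Big/\sum_i\nabla_iW_B.\]
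Comparing leading terms shows that the elements
$\nabla^\lambda(h_{\beta_B}u^\mu)$, with $\lambda\ge0$ and $0\le\mu_i<D$,
form a basis of $W_B$. Since the $\nabla_i$ commute, those with
$\lambda\ne0$ span $\sum_i\nabla_iW_B$. So the monomials $h_{\beta_B}u^\mu$
with $0\le\mu_i<D$ form a basis of $\overline W_B$, of bounded size.

A monomial $h_{\beta_B}u^\mu$ with some $\mu_i\ge D$ is reduced by one
application of $\nabla_i$ to monomials of lower degree. The coefficients in
this reduction lie in $\Q[x]$ and have bounded degree. For $\beta\in B$ it
follows that the coordinates of $h_\beta$ in $\overline W_B$ are polynomials
in $\Q[x]$ of degree $O(L)$.

\smallskip\noindent{\em An integral choice of generators.}
Let $r$ be the rank of these coordinate vectors over $\Q(x)$, and fix $r$
coordinates on which they have rank $r$. Each $r$-subset of $B$ now
determines a minor. Define the valuation of a polynomial to be the least
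$p$-adic valuation of a coefficient. Let $I_B$ be an $r$-subset whose minor
has least valuation. Cramer's rule, scaled by a power of $p$, gives
\begin{equation}
\label{eq:cramer}
\Delta_Bh_\beta=\sum_{i\in I_B}R^B_{\beta i}\,h_i\quad\text{in }\overline W_B\qquad(\beta\in B).
\end{equation}
Here $\Delta_B$ and the $R^B_{\beta i}$ are $p$-integral polynomials of
degree $O(L)$, and $\Delta_B\not\equiv0\pmod p$. If $r=0$ we take
$\Delta_B=1$.

If $B'$ is a child of $B$, then $W_{B'}\subseteq W_B$. So the relations
(\ref{eq:cramer}) for $B'$ also hold in $\overline W_B$. The $h_i$ with
$i\in I_B$ are independent there, and therefore
\begin{equation}
\label{eq:child}
\Delta_{B'}R^B_{\beta i}=\sum_{j\in I_{B'}}R^{B'}_{\beta j}R^B_{ji}\qquad(\beta\in B').
\end{equation}

\smallskip\noindent{\em The algorithm.}
Going from small cubes to large ones, we compute the polynomials
$S_{B,i}=\sum_{\beta\in B}F_\beta R^B_{\beta i}$ modulo $p^m$. By
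(\ref{eq:child}),
\[S_{B,i}=\sum_{B'\text{ child of }B}\ \frac1{\Delta_{B'}}\sum_{j\in I_{B'}}S_{B',j}R^B_{ji},\]
and each division is exact. For the largest cube $B$, apply $\Lambda$ to
(\ref{eq:cramer}) and use (\ref{eq:congruent}). This gives
$\Delta_B\sum_\beta F_\beta c_\beta\equiv\sum_iS_{B,i}c_i$, so one more
exact division yields the output.

For a cube of side $L$, Kronecker substitution turns the polynomials
involved into univariate polynomials of degree $O(L^n)$. To divide by
$\Delta$, fix a monic polynomial that is irreducible modulo $p$, of degree
$O(L^n)$ but larger than the degrees of $\Delta$ and of the quotient.
Modulo this polynomial and $p^m$, the element $\Delta$ is a unit, and we
multiply by its precomputed inverse. With fast polynomial arithmetic a cube
takes $L^n(\log p)^{O(1)}$ bit operations. There are $O((p/L)^n)$ cubes of
side $L$, and $O(\log p)$ values of $L$.
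\end{proof}

\begin{theorem}
\label{thm:count}
A fixed counting matrix of dimension $n$ can be multiplied exactly by a
vector of $b$-bit integers with $O(q^{n+\epsilon}b)$ bit operations, for all
$\epsilon>0$.
\end{theorem}
\begin{proof}
Let $q=p^a$, and let $a_0$ be a constant chosen below. If $a<a_0$, identify
$\F_q$ with $\F_p^a$. This gives a counting matrix over $\F_p$ of dimension
$an$. So we may assume that $a=1$ or $a\ge a_0$.

We first reduce to the case $X=Y=\F_q^n$. On the space containing $X$,
choose a random affine map $\pi$ to $\F_q^n$ and random affine forms
$\ell_1,\ldots,\ell_J$. Set
\[\mu(x)=\#\{w\in\F_q^J:w_j^2+w_j=\ell_j(x)\text{ for all }j\},\]
which is zero or a power of two. Call $x\in X$ {\em isolated} if it is the
only point of $X$ in its fiber under $\pi$ at which $\mu>0$. The values of
$w^2+w$ have density between $1/2$ and $2/3$ in $\F_q$. Choose a bounded $J$
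with $|X|q^{-n}(2/3)^J\le1/2$. By pairwise independence, each $x$ is
isolated with probability at least $2^{-J-1}$. Hence there are $O(\log q)$
choices that together isolate every point. Do the same for $Y$, with
$\pi'$ and $\mu'$. For each pair of choices,
\[K'(\xi,\eta)=\sum_{\pi(x)=\xi,\ \pi'(y)=\eta}\mu(x)\mu'(y)K(x,y)\]
is a counting matrix on $\F_q^n\times\F_q^n$. Up to scaling by powers of
two, it contains the submatrix of $K$ on the isolated points. So
$O(\log^2q)$ such products give the product by $K$.

We treat the signs and bit positions of the input separately, so we may
assume that the input $f$ has entries in $\{0,1\}$. Substituting the
equations of $Z$ into the norm form of a field extension of $\F_q$ replaces
them by a single equation $P=0$ of bounded degree. It now suffices to
compute
\[g(x)=\sum_{y,z:\ P(x,y,z)\ne0}f(y),\]
since $(Kf)(x)=q^k\sum_yf(y)-g(x)$. As $0\le g(x)\le q^{n+k}$, we may work
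modulo $p^m$ with $m=a(n+k)+1$.

Let $R$ be the Galois ring of characteristic $p^m$ with residue field
$\F_q$. Represent $\F_q$ by the Teichm\"uller set $\{v\in R:v^q=v\}$. Raise
the coefficients of $P$ to the power $p^i$, and let $P_i$ be a lift of the
result to $R$. Set
\[\Pi=\prod_{i<a}P_i(x^{p^i},y^{p^i},z^{p^i})^{p-1}.\]
Then $\Pi\equiv P^{q-1}\pmod p$. Consequently $1-(1-\Pi^m)^m$ takes the
value $1\in R$ where $P\ne0$, and the value $0$ where $P=0$. So $g$ is a
fixed linear combination of the functions $\sum_{y,z}f(y)\Pi(x,y,z)^j$ with
$1\le j\le m^2$.

The polynomial $\Pi^j$ has degree $O(jq)$. The sum $\sum_zz^\delta$ vanishes
unless $q-1$ divides every entry of $\delta$, which leaves $m^{O(1)}$
vectors $\delta$. For each of them we compute (\ref{eq:core}) with $Q=\Pi^j$
and $F_\beta=\sum_yf(y)y^\beta$, and evaluate the result at all
Teichm\"uller points $x$. Since $v^q=v$, both the $F_\beta$ and the final
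evaluation are given by DFTs of length $q-1$ over $R$ along each axis. By
Bluestein's method and fast polynomial multiplication, these take
$\softoh(q^n)$ bit operations.

If $a\ge a_0$, Lemma \ref{lem:small} computes (\ref{eq:core}) with
$q^n(p\log q)^{O(1)}$ bit operations. The exponent $O(1)$ does not depend on
$a_0$, so this is $O(q^{n+\epsilon})$ once $a_0$ is large. If $a=1$, then
$m$ and $j$ are bounded and Lemma \ref{lem:large} applies.
\end{proof}

\begin{corollary}
\label{cor:bits}
Suppose a circuit has cost $C\le N^{O(1)}$, depth $(\log N)^{O(1)}$, and
constants of modulus at most $N^{O(1)}$. Then it can be evaluated at
precision $b$ with $O(CN^\epsilon b^{1+\epsilon})$ bit operations, for all
$\epsilon>0$.
\end{corollary}
\begin{proof}
Each level increases magnitudes and errors by a factor of at most
$N^{O(1)}$. So fixed point numbers with $b+(\log N)^{O(1)}$ bits suffice.
Use fast integer multiplication for the constants. At a counting gate, apply
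Theorem \ref{thm:count} to the real and imaginary parts.
\end{proof}

\section{The subgroup chain reduction}
\label{sec:chain}

In this section $G$ is a group of matrices over $\F_q$ that is an algebraic
set. A {\em counting family} is a family $(\kappa_s)_{s\in S}$ in $\Z[G]$
whose coefficients form a counting matrix on $S\times G$. The disjoint union
of two counting families is again one. So is their product
$(\kappa_s\kappa'_{s'})$, indexed by $S\times S'$, because we can include
the two group elements being multiplied among the variables that are
counted. Call an automorphism of $G$ {\em admissible} if it takes counting
families to counting families, up to renaming the indices.

For a subgroup $H$ and a subset $\lambda\subseteq\irr(H)$, let $e_\lambda$
be the central idempotent of $\C[H]$ that acts as the identity exactly on
the members of $\lambda$.

\begin{definition}
A subgroup $H$ is {\em $r$-separable} if $\irr(H)$ can be partitioned into
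{\em cells} $\lambda$ of bounded size in such a way that
\[e_\lambda=\sum_{s\in S}L_{\lambda s}\kappa_s,\]
where $(\kappa_s)$ is a counting family with $|S|=O(q^r)$, and the matrix
$L$ has a linear circuit of cost $\softoh(q^r)$.
\end{definition}

\begin{definition}
A chain $G=H_0\ge H_1\ge\cdots\ge H_k=1$ of bounded length is {\em good} if
there are integers $r_0,\ldots,r_{k-1}$ such that:
\begin{enumerate}
\item each $H_i$ with $i<k$ is $r_i$-separable;
\item the restriction of every irreducible representation of $H_i$ to
$H_{i+1}$ has bounded multiplicities;
\item $|G|=\Theta(q^n)$, where $n=r_0+2(r_1+\cdots+r_{k-1})$.
\end{enumerate}
\end{definition}

We need random measurements that are themselves given by counting. For a
function $a$ on $G$ and $h\in\C[G]$, write $a(h)=\sum_ga(g)h_g$. Let $\|h\|$
be the Euclidean norm of the coefficient vector of $h$.

\begin{lemma}
\label{lem:random}
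Suppose we are given at most $|G|$ subspaces of $\C[G]$, of bounded
dimension. Then there are $O(\log|G|)$ functions of the form
\[a(g)=\#\{w\in\F_q:w^2+w=\phi(g)\}-1,\]
with $\phi$ a polynomial of degree at most $3$ in the entries of $g$, such
that every $h$ in any of the subspaces has $|a(h)|\ge\|h\|/4$ for one of
them.
\end{lemma}
\begin{proof}
Choose $\phi$ uniformly at random. The values $a(g)$ are $4$-wise
independent. They lie in $\{-1,0,1\}$ and have mean zero and variance at
least $2/3$. For a unit vector $h$ we get $\mathbb E|a(h)|^2\ge2/3$ and
$\mathbb E|a(h)|^4\le3$. By the Paley--Zygmund inequality, $|a(h)|\ge1/2$
with probability at least $1/20$.

Take a $(4\sqrt{|G|})^{-1}$-net in the unit sphere of each subspace. These
nets have $|G|^{O(1)}$ points in all. By a union bound, there are
$O(\log|G|)$ functions $a$ such that each point has $|a(h)|\ge1/2$ for one
of them. The lemma follows because $|a(h)|\le\sqrt{|G|}\,\|h\|$ for all $h$.
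\end{proof}

\begin{theorem}[main]
\label{thm:main}
If $G$ has a good chain, then $\irr(G)$ can be chosen so that, for every
admissible automorphism $\gamma$, the $\gamma$-DFT has a circuit of cost
$\softoh(|G|)$.
\end{theorem}
\begin{proof}
For a tuple $\lambda=(\lambda_1,\ldots,\lambda_{k-1})$, where $\lambda_i$ is
a cell of $H_i$, set $E_\lambda=e_{\lambda_1}\cdots e_{\lambda_{k-1}}$. The
factors commute, because the subgroups are nested. So the $E_\lambda$ are
orthogonal self-adjoint idempotents with sum $1$. For each irreducible
$\rho$, choose an orthonormal basis made up of bases of the images of the
$\rho(E_\lambda)$.

Each $\rho(E_\lambda)$ has bounded rank. Indeed, an irreducible
representation of $H_{i-1}$ has a bounded number of constituents in
$\lambda_i$, counted with multiplicity, and the irreducible representations
of $H_{k-1}$ have bounded dimension. The same rank bound holds for
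$\rho(\gamma(E_\mu))$. For a cell $\nu$ of $G$, the {\em block}
$e_\nu E_\lambda\,\C[G]\,\gamma(E_\mu)$ therefore has bounded dimension. The
group algebra is the direct sum of the blocks, and the components of $f$ are
\[f_{\nu\lambda\mu}=e_\nu E_\lambda\,f\,\gamma(E_\mu).\]

Consider an entry of $(\gamma\sigma)(f)T_\sigma$. Its row is indexed by a
basis vector in the image of some $(\gamma\sigma)(E_\lambda)$. Its column is
indexed by a basis vector in the image of some $\sigma(E_\mu)$, which
$T_\sigma$ carries into the image of $(\gamma\sigma)(\gamma(E_\mu))$. Let
$\nu$ be the cell of $\gamma\sigma$. Then the entry is a linear function of
$f_{\nu\lambda\mu}$ alone, of norm at most $\sqrt{|G|}$.

Apply Lemma \ref{lem:random} to the nonzero blocks. On each block, the map
$h\mapsto(a(h))_a$ has a left inverse of norm at most $4$. So each output is
a linear combination of $O(\log|G|)$ numbers $a(f_{\nu\lambda\mu})$, with
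coefficients of modulus at most $4\sqrt{|G|}$. It remains to compute all the
$a(f_{\nu\lambda\mu})$ for one function $a$.

Let $\kappa^{(i)}$ and $L^{(i)}$ be the counting family and the matrix for
$H_i$. We first compute the array
\[M(s_0,\ldots,s_{k-1},s'_1,\ldots,s'_{k-1})=
a\Big(\kappa^{(0)}_{s_0}\cdots\kappa^{(k-1)}_{s_{k-1}}\ f\
\gamma\big(\kappa^{(1)}_{s'_1}\cdots\kappa^{(k-1)}_{s'_{k-1}}\big)\Big).\]
It has $O(q^n)$ entries. By the form of $a$ and the admissibility of
$\gamma$, the map $f\mapsto M$ is a difference of two counting matrices of
dimension $n$. So it has cost $O(q^n)$.

Now apply $L^{(i)}$ along the axis $s_i$ and along the axis $s'_i$, for each
$i$. The number of cells of $H_i$ is $O(q^{r_i})$, since their idempotents
are linearly independent. So each of these steps costs $\softoh(q^n)$. By
multilinearity, the resulting array consists of the numbers
$a(f_{\nu\lambda\mu})$.
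\end{proof}

The counting gates in this circuit act directly on the input. On integer
data they can therefore be evaluated without rounding, and the rest of the
circuit is exact arithmetic.

\section{Exponent one for classical groups of bounded dimension}
\label{sec:classical}

We now construct good chains. Let $H$ be one of the groups $\SL_m$, $\GL_m$,
$\SU_m$, $\GU_m$, $\Sp_{2m}$, $\Spin_m$ over $\F_q$, with $m$ bounded. It is
the group of rational points of a connected reductive group $\mathbf H$. Let
$r$ be the dimension of a maximal torus of $\mathbf H$, and let $W$ be the
Weyl group. We realize $\mathbf H$ by matrices of bounded size, subject to
equations of bounded degree.

Let $T$ run over the groups of rational points of the rational maximal tori,
taking one torus from each $H$-conjugacy class. There are at most $|W|$ of
these groups. Each is an algebraic set of size $\Theta(q^r)$. Deligne and
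Lusztig attach a virtual character $R_{T,\theta}$ of $H$ to each character
$\theta$ of $T$. We use the following facts from \cite[\S\S4--7]{DL}; see
also \cite[Chapter 7]{Carter}.
\begin{itemize}
\item[(D1)] $R_{T,\theta}(h)=\sum_{t\in T}k_T(h,t)\theta(t)$, where
$k_T(h,t)$ does not depend on $\theta$ and vanishes unless $t$ is conjugate
to the semisimple part of $h$. In particular at most $|W|$ terms are
nonzero.
\item[(D2)] $\langle R_{T,\theta},R_{T,\theta}\rangle\le|W|$. The pairs
$(T,\theta)$ fall into {\em geometric conjugacy classes} of size at most
$|W|^2$, and virtual characters from different classes have no common
constituent.
\item[(D3)] The regular character of $H$ is a rational linear combination
$\sum_Tc_T\sum_\theta R_{T,\theta}$, with $|c_T|\le|H|$.
\end{itemize}
We also use a description of the conjugacy classes.
\begin{itemize}
\item[(D4)] There is a set $\mathcal U\subseteq H$ of bounded size such that
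every class contains an element with Jordan decomposition $tu$, where $t$
lies in some $T$ and $u\in\mathcal U$.
\end{itemize}
To see (D4), recall that $u$ lies in the connected centralizer of $t$. This
is a reductive group determined by the torus and a set of roots, so there
are boundedly many possibilities. Each has a bounded number of rational
unipotent classes \cite[Chapters 3 and 5]{Carter}. It follows from (D4) that
only boundedly many classes share a characteristic polynomial on the natural
module.

Define a cell to be the set of constituents of the $R_{T,\theta}$ in one
geometric conjugacy class. By (D2) and (D3), the cells have bounded size and
partition $\irr(H)$. Moreover
\begin{equation}
\label{eq:reg}
\reg_\lambda:=\sum_{\chi\in\lambda}\chi(1)\chi=\sum_{(T,\theta)\text{ belonging to }\lambda}c_TR_{T,\theta}.
\end{equation}

\begin{lemma}
\label{lem:separable}
The matrix $(\reg_\lambda(s))$, where $s$ runs over representatives of the
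conjugacy classes, has a linear circuit of cost $\softoh(q^r)$. The group
$H$ is $r$-separable.
\end{lemma}
\begin{proof}
There are $O(q^r)$ classes, by (D4). Apply the sparse matrices $k_T$, then
the DFT of each $T$, and then form the sums in (\ref{eq:reg}). This proves
the first claim.

Let $S$ be the disjoint union of the sets $Tu$ with $u\in\mathcal U$. The
elements $\kappa_s=\sum_{x\in H}xs^{-1}x^{-1}$, for $s\in S$, form a
counting family. With class representatives chosen in $S$,
\[e_\lambda=\frac1{|H|}\sum_{h\in H}\reg_\lambda(h)h^{-1}
=\sum_{\text{representatives }s}\frac{\reg_\lambda(s)}{|H|\,|C_H(s)|}\,\kappa_s.\qedhere\]
\end{proof}

The next lemma is our tool for bounding multiplicities.

\begin{lemma}
\label{lem:envelope}
Every irreducible character $\chi$ of $H$ is a constituent of a character
$\chi^+$ that satisfies $|\chi^+(h)|^2=O(|C_H(h)|/q^r)$ for all $h\in H$.
\end{lemma}
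\begin{proof}
We first prove the bound for $R_{T,\theta}$. By (D1), Cauchy--Schwarz and
Parseval's identity,
\[|R_{T,\theta}(h)|^2\le|W|\sum_t|k_T(h,t)|^2=\frac{|W|}{|T|}\sum_{\theta'}|R_{T,\theta'}(h)|^2.\]
By (D2), the last sum is at most a constant times
$\sum_{\chi'\in\irr(H)}|\chi'(h)|^2=|C_H(h)|$.

Let $\lambda$ be the cell of $\chi$. Consider the integer matrix of inner
products $\langle R_{T,\theta},\chi'\rangle$, with rows indexed by the pairs
belonging to $\lambda$ and columns indexed by $\chi'\in\lambda$. Its size
and its entries are bounded, so only finitely many matrices arise. By
(\ref{eq:reg}), some integer combination of the rows is positive in every
column. Fix one such combination for each of the finitely many matrices. The
same combination of the $R_{T,\theta}$ is the required $\chi^+$.
\end{proof}

Suppose $H\le G$ are two groups from our list, with maximal tori of
dimensions $r$ and $r'$. For irreducible characters $\sigma$ of $H$ and
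$\chi$ of $G$, Lemma \ref{lem:envelope} gives
\begin{equation}
\label{eq:mult}
\langle\chi|_H,\sigma\rangle\le\langle\chi^+|_H,\sigma^+\rangle
=O\Big(q^{-(r+r')/2}\sum_{h}[C_G(h):C_H(h)]^{1/2}\Big),
\end{equation}
where $h$ runs over representatives of the classes of $H$. Below, $k(h)$ is
the algebraic multiplicity of the eigenvalue $1$ of $h$ on the natural
module of $H$.

\subsection{The linear and unitary groups}

\begin{lemma}
\label{lem:linear}
The groups $\SL_m(\F_q)$ and $\SU_m(\F_q)$ have good chains.
\end{lemma}
\begin{proof}
First take $H=\GL_j$ inside $G=\GL_{j+1}$. Then $H$ is the stabilizer of a
pair consisting of a vector $v$ and a linear form $v^*$ with $v^*(v)=1$. The
index $[C_G(h):C_H(h)]$ is at most the number of such pairs fixed by $h$,
which is at most $q^{2k(h)+1}$. Counting characteristic polynomials, there
are $O(q^{j-k})$ classes with $k(h)=k$. So the sum in (\ref{eq:mult}) is
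$O(q^{j+1/2})$. Since $r+r'=2j+1$, the multiplicities are bounded.

For $\GU_j\le\GU_{j+1}$, use unit vectors in place of pairs. There are
$O(q^{2k(h)+1})$ fixed unit vectors. There are again $O(q^{j-k})$ classes
with $k(h)=k$, since the eigenvalues are permuted by $z\mapsto z^{-q}$. The
conclusion is the same.

In $\SL_m$, let $H_i\cong\GL_{m-i}$ consist of the matrices
$\mathrm{diag}(h,1,\ldots,1,\det h^{-1})$, for $1\le i\le m$. Only the
restriction from $\SL_m$ to $H_1$ remains to be checked. An irreducible
representation of $\SL_m$ is contained in one of $\GL_m$. The latter has
bounded multiplicities on $\GL_{m-1}\times\GL_1$. Let $Z$ be the group of
scalar matrices. Then $ZH_1$ has index at most $m$ in
$\GL_{m-1}\times\GL_1$, so the multiplicities on $ZH_1$ are bounded. As $Z$
acts by scalars, so are the multiplicities on $H_1$. The same argument
applies to $\SU_m$.

Separability is Lemma \ref{lem:separable}, and
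$(m-1)+2\sum_{j<m}j=m^2-1$, as required.
\end{proof}

\subsection{The orthogonal groups}

We take quadratic spaces to be nonsingular. In characteristic two and odd
dimension, this allows the bilinear form a one-dimensional radical on which
the quadratic form is nonzero.

\begin{lemma}
\label{lem:spin}
The spin group of a quadratic space of dimension $m\ge3$ over $\F_q$ has a
good chain.
\end{lemma}
\begin{proof}
A space $V$ of dimension $j+1\ge3$ has a nonsingular hyperplane $V'$. The
group $H=\Spin(V')$ acts trivially on $V/V'$, and it has bounded index in
the stabilizer of $V'$ in $G=\Spin(V)$. Hence, up to a constant factor,
$[C_G(h):C_H(h)]$ is at most the number of hyperplanes $cV'$ with
$c\in C_G(h)$. These are kernels of $h$-invariant linear forms, so there are
$O(q^{k(h)})$ of them.

The eigenvalues of $h$ are permuted by inversion. So there are
$O(q^{(j-k)/2})$ classes with $k(h)=k$, and the sum in (\ref{eq:mult}) is
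$O(q^{j/2})$. Since $r+r'=\lfloor j/2\rfloor+\lfloor(j+1)/2\rfloor=j$, the
multiplicities are bounded.

We obtain a chain $\Spin_m>\cdots>\Spin_2>1$, in which $\Spin_2$ is abelian.
Lemma \ref{lem:separable} applies to its members, and
$\lfloor m/2\rfloor+2\sum_{j<m}\lfloor j/2\rfloor=\binom m2$.
\end{proof}

\subsection{The symplectic groups}

For even $q$ we have $\Sp_{2m}(\F_q)\cong\Spin_{2m+1}(\F_q)$, which is
already covered. Let $q$ be odd and write $G_m=\Sp_{2m}(\F_q)$. The
stabilizer in $G_m$ of a nonzero vector is $J_m=G_{m-1}\ltimes Y_m$, where
$Y_m$ is a Heisenberg group of order $q^{2m-1}$ with center $Z\cong\F_q$. We
use the chain
\begin{equation}
\label{eq:spchain}
G_m>J_m>G_{m-1}>J_{m-1}>\cdots>G_1>J_1>1.
\end{equation}

For each nontrivial character $\psi$ of $Z$, the irreducible representation
of $Y_m$ with central character $\psi$ extends to the Weil representation
$\eta_\psi$ of $J_m$, of dimension $q^{m-1}$. Its character vanishes outside
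the conjugates of $G_{m-1}\times Z$, and $|\eta_\psi(g)|^2=|\ker(g-1)|$ for
$g\in G_{m-1}$ \cite{Ger}. By Clifford theory, the irreducible
representations of $J_m$ are the following, without repetition:
\begin{itemize}
\item[(a)] $\eta_\psi\otimes\tau$, with $\psi\ne1$ and
$\tau\in\irr(G_{m-1})$;
\item[(b)] $\tau\in\irr(G_{m-1})$, with $Y_m$ acting trivially;
\item[(c)] for $m\ge2$, the representations
$\Ind_{J_{m-1}Y_m}^{J_m}(\sigma\otimes\xi)$ with $\sigma\in\irr(J_{m-1})$.
Here $\xi$ is a fixed nontrivial character of $Y_m/Z$ whose stabilizer in
$G_{m-1}$ is $J_{m-1}$.
\end{itemize}

\begin{lemma}
\label{lem:jacobi}
The group $J_m$ is $m$-separable.
\end{lemma}
\begin{proof}
We use induction on $m$. A cell is obtained by fixing the type, fixing
$\psi$ in type (a), and letting $\tau$ or $\sigma$ run over a cell
$\lambda$. We give a counting family of size $O(q^m)$ for each type.

For type (a), let $s$ run over class representatives of $G_{m-1}$ and let
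$z\in Z$. The elements $sz$ are pairwise non-conjugate in $J_m$, because
$\eta_\psi(sz)=\eta_\psi(s)\psi(z)$ and $\eta_\psi(s)\ne0$. Put
$\kappa_{s,z}=\sum_{x\in J_m}x(sz)^{-1}x^{-1}$. These elements belong to a
counting family indexed by $S\times Z$, with $S$ as in Lemma
\ref{lem:separable}. The idempotent of the cell $(\psi,\lambda)$ is
\[\frac{q^{m-1}}{|J_m|}\sum_s\reg_\lambda(s)\,\frac{\eta_\psi(s)}{|C_{J_m}(s)|}\sum_z\psi(z)\,\kappa_{s,z}.\]
The required circuit performs DFTs over $Z$, rescales, and applies the
circuit of Lemma \ref{lem:separable} once for each $\psi$.

For type (b) the idempotent is $e_\lambda\cdot|Y_m|^{-1}\sum_{y\in Y_m}y$,
and we multiply the counting family of $G_{m-1}$ by $\sum_yy$.

For type (c), write $\xi=\psi_0\circ\ell$, where $\ell$ is a linear form on
$Y_m/Z$ and $\psi_0$ is a character of $\F_q$. The idempotent is
\[\frac1{|J_{m-1}|\,|Y_m|}\sum_{c\in\F_q}\psi_0(-c)\sum_{x\in G_{m-1}}x\Big(e_\lambda\sum_{\ell(y)=c}y\Big)x^{-1}.\]
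Substituting the counting family of $J_{m-1}$ for $e_\lambda$ in the inner
sum gives a counting family with the one additional index $c$. The circuit
forms the weighted sum over $c$ and then applies the circuit for $J_{m-1}$.
\end{proof}

\begin{lemma}
\label{lem:sp}
The chain (\ref{eq:spchain}) is good.
\end{lemma}
\begin{proof}
Both $G_j$ and $J_j$ are $j$-separable, and
$m+2\sum_{j\le m}j+2\sum_{j<m}j=2m^2+m$. It remains to bound multiplicities.
We prove two claims.

\smallskip\noindent{\em Claim 1. If $\eta$ is a Weil representation of $G_j$
and $\tau$ is irreducible, then $\eta\otimes\tau$ has bounded
multiplicities.}
By Lemma \ref{lem:envelope},
\[\langle\eta\tau,\tau'\rangle\le\langle\eta\tau^+,\tau'^+\rangle=O\Big(q^{-j}\sum_gq^{k(g)/2}\Big),\]
where $g$ runs over class representatives. There are $O(q^{j-k/2})$ classes
with $k(g)=k$, and the claim follows.

\smallskip\noindent{\em Claim 2. If $\sigma\in\irr(J_j)$, then
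$\Ind_{J_j}^{G_j}\sigma$ has bounded multiplicities.}
We reduce to Claim 1 by parabolic induction, a device from \cite{GGP}. For
some $i\ge1$, the representation $\sigma$ arises by $i-1$ applications of
construction (c) from a representation $\sigma_0$ of $J_{j-i+1}$ of type (a)
or (b). Let $P=(\GL_i\times G_{j-i})\ltimes U$ be the stabilizer of the
isotropic subspace spanned by the $i$ vectors fixed in this process. Let $N$
be the upper unitriangular subgroup of $\GL_i$, and set
$K=(N\times G_{j-i})\ltimes U$. The $i-1$ characters $\xi$ are nontrivial
characters of the $i-1$ superdiagonal entries of $N$. So their product is a
nondegenerate character $\xi_N$ of $N$, and
\[\Ind_{J_j}^{G_j}\sigma=\Ind_K^{G_j}(\xi_N\otimes\sigma_0),\]
where $K$ acts on $\sigma_0$ through its quotient $J_{j-i+1}$.

We use three standard facts. First, parabolic induction and parabolic
restriction take an irreducible representation to one of bounded length
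\cite[Chapter 9]{Carter}. Second, the Gelfand--Graev representation
$\Gamma=\Ind_N^{\GL_i}\xi_N$ is multiplicity free \cite[Chapter 8]{Carter}.
Third, let $Q\le\GL_i$ consist of the matrices with last row
$(0,\ldots,0,1)$. Then an irreducible cuspidal representation $\pi$ of
$\GL_i$ satisfies $\pi|_Q=\Ind_N^Q\xi_N$ \cite{Gel}.

If $\sigma_0=\tau$ has type (b), our representation is
$\Ind_P^{G_j}(\Gamma\otimes\tau)$. The multiplicity of an irreducible $\chi$
in it is at most the length of the parabolic restriction of $\chi$, so it is
bounded.

Now let $\sigma_0=\eta_\psi\otimes\tau$. Realize a Weil representation
$\eta$ of $G_j$ in its mixed model \cite{Ger}. This consists of functions on
$\F_q^i$ with values in a Weil representation of $G_{j-i}$. The group $P$
permutes the nonzero points transitively, with stabilizer
$P'=(Q\times G_{j-i})\ltimes U$. Let $\eta'$ be the representation of $P'$
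on the functions supported at the point it fixes. For a suitable choice of
$\eta$ we have $\eta'|_K=\eta_\psi$. Since $\eta|_P$ contains
$\Ind_{P'}^P\eta'$,
\[\eta\otimes\Ind_P^{G_j}(\pi\otimes\tau)\ \supseteq\
\Ind_{P'}^{G_j}\big(\eta'\otimes\Ind_N^Q\xi_N\otimes\tau\big)
=\Ind_K^{G_j}(\xi_N\otimes\sigma_0).\]
The left side has bounded multiplicities, by Claim 1 and the bound on
length. This proves Claim 2.

\smallskip
Claim 2 and Frobenius reciprocity handle restriction from $G_j$ to $J_j$.
The restrictions to $G_{j-1}$ of the three types of representations of $J_j$
are $\eta_\psi\otimes\tau$, $\tau$, and $\Ind_{J_{j-1}}^{G_{j-1}}\sigma$.
The first is covered by Claim 1, the second is irreducible, and the third is
covered by Claim 2.
\end{proof}

\begin{theorem}
\label{thm:bounded}
Let $G$ be a special linear, special unitary, symplectic or spin group of
bounded dimension over $\F_q$ that is quasisimple. Then $\irr(G)$ can be
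chosen so that, for every automorphism $\gamma$, the $\gamma$-DFT has cost
$\softoh(|G|)$.
\end{theorem}
\begin{proof}
By Steinberg's theorem \cite[Theorems 30 and 36]{St}, $\gamma$ is a product
of inner, diagonal, graph and field automorphisms. So it acts on matrix
entries by an automorphism of $\F_q$, followed by a polynomial map of
bounded degree. The first operation only changes the coefficients of the
equations that define a counting family. The second can be added to those
equations. Thus $\gamma$ is admissible. Now apply Theorem \ref{thm:main} to
the chain of Lemma \ref{lem:linear}, \ref{lem:spin} or \ref{lem:sp}.
\end{proof}

\section{The normal subgroup reduction}
\label{sec:normal}

To pass to other groups we work with {\em twisted group algebras}. Such an
algebra $A$ for $G$ has a basis $(u_g)_{g\in G}$ in which $u_gu_h$ is a
scalar of modulus one times $u_{gh}$. A DFT for $A$ is an isomorphism onto a
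direct sum of matrix algebras that takes each $u_g$ to unitary matrices. An
automorphism of $A$ is {\em monomial} if it permutes the $u_g$ up to scalars
of modulus one. For such an automorphism $\gamma$, we define the
$\gamma$-DFT as before. For a subgroup $N$, let $A_N$ be the span of the
$u_n$ with $n\in N$. The {\em overhead} of a circuit is its cost divided by
its number of inputs.

\begin{theorem}
\label{thm:normal}
Let $A$ be a twisted group algebra for $G$, and let $N$ be normal in $G$.
Suppose that, for some choice of $\irr(A_N)$, the $\gamma$-DFT of $A_N$ has
overhead at most $c$ for every automorphism $\gamma$ given by conjugation by
some $u_g$. Suppose also that every twisted group algebra for a subgroup of
$G/N$ has a DFT with overhead at most $c'$. Then $A$ has a DFT with overhead
at most $c+c'+O(1)$.
\end{theorem}
\begin{proof}
Let $x$ run over coset representatives of $N$. Conjugation by $u_x$ gives
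representations $x\sigma$ and unitary matrices $T_{x,\sigma}$, for
$\sigma\in\irr(A_N)$. Write the input as $\sum_xf_xu_x$ with $f_x\in A_N$.
With overhead $c+O(1)$ we compute
\begin{equation}
\label{eq:groupoid}
\sum_xf_xu_x\ \longmapsto\ \sum_{x,\sigma}(x\sigma)(f_x)\,T_{x,\sigma}\otimes[x,\sigma],
\end{equation}
where $[x,\sigma]$ is a formal arrow from $\sigma$ to $x\sigma$.

Suppose $u_xu_y=vu_z$, with $v\in A_N$ and $z$ a representative. By Schur's
lemma, $(z\sigma)(v)T_{z,\sigma}=\zeta\,T_{x,y\sigma}T_{y,\sigma}$ for a
scalar $\zeta$ of modulus one. Define
$[x,y\sigma][y,\sigma]=\zeta[z,\sigma]$, and let products of arrows that do
not compose be zero. Then (\ref{eq:groupoid}) is an isomorphism of algebras.

Consider an orbit $\mathcal O$ of $G/N$ on $\irr(A_N)$. Fix
$\sigma\in\mathcal O$, with stabilizer $I\le G/N$. The arrows from $\sigma$
to itself span a twisted group algebra $A_{\mathcal O}$ for $I$. Choose an
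arrow $t_\tau$ from $\sigma$ to each $\tau\in\mathcal O$. Up to a scalar of
modulus one, each arrow from $\tau$ to $\tau'$ is $t_{\tau'}wt_\tau^{-1}$
for a unique arrow $w$ from $\sigma$ to itself. So, after rescaling and
reordering the coordinates, (\ref{eq:groupoid}) becomes an isomorphism
\[A\ \cong\ \bigoplus_{\mathcal O}M_{|\mathcal O|\dim\sigma}(A_{\mathcal O}).\]
Apply a DFT of $A_{\mathcal O}$ to every matrix entry. These transforms have
$|G|$ inputs in total, so they add overhead at most $c'$. Each $u_g$ is sent
to block monomial matrices with unitary blocks, so the result is a DFT.
\end{proof}

\begin{lemma}
\label{lem:abelian}
Let $A$ be a twisted group algebra for a nontrivial abelian group $N$. Then
$\irr(A)$ can be chosen so that, for every monomial automorphism $\gamma$,
the $\gamma$-DFT has overhead $O(\log|N|)$.
\end{lemma}
\begin{proof}
Let $M$ be a subgroup that is maximal subject to $A_M$ being commutative.
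Conjugation by any $u_m$ is diagonal in the basis $(u_n)$, so $A_M$ is its
own centralizer. Hence the minimal idempotents $e$ of $A_M$ have rank one.
Choose the basis vectors of the representations in their images.

Rescale so that $m\mapsto u_m$ is a homomorphism on $M$. The abelian group
$M\times M$ acts on $A$ by $f\mapsto u_mf\gamma(u_{m'})$. The joint
eigenspaces are the spaces $eA\gamma(e')$, of dimension at most one. As in
the proof of Theorem \ref{thm:main}, each output of the $\gamma$-DFT depends
on just one of these components of $f$.

The action permutes the lines $\C u_n$. The span of an orbit is induced from
a character of a subgroup, and this character extends to $M\times M$. So
after a diagonal rescaling, the action on this span is diagonalized by the
DFT of an abelian group whose order is the size of the orbit. These DFTs
compute all the components.
\end{proof}

Theorem \ref{thm:normal} and Lemma \ref{lem:abelian} already give
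polylogarithmic overhead for solvable groups, by induction with $N$ a
minimal normal subgroup. Compare \cite{QL}.

\section{A new upper bound for all finite groups}

The remaining ingredient is the case of a nonabelian simple group $S$. Let
$\widehat S$ be its universal central extension. We use the Classification
Theorem, together with the known Schur multipliers and automorphism groups.
In particular $|\widehat S|=O(|S|\log|S|)$. With finitely many exceptions,
$\widehat S$ is the double cover of an alternating group or a simply
connected group of Lie type.

\begin{lemma}
\label{lem:simple}
For every $\epsilon>0$, the set $\irr(\widehat S)$ can be chosen so that,
for every automorphism $\gamma$, the $\gamma$-DFT has cost
$O(|S|^{\omega/2+\epsilon})$ if $S$ is of exceptional Lie type, and cost
$O(|S|^{1+\epsilon})$ otherwise.
\end{lemma}
\begin{proof}
Finitely many groups can be absorbed into the constant.

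Suppose $S$ is exceptional. The double subgroup reduction
\cite[Theorem 12]{HU} computes a DFT of a group $G$ in
$O(|G|\log|G|/|HK|)$ rounds, for subgroups $H$ and $K$. Each round takes
$|H|$ DFTs of $K$, $|K|$ DFTs of $H$, and
$O((|G|+|H||K|)^{\omega/2+\epsilon})$ further operations. Take $H$ to be a
Borel subgroup of $\widehat S$ and $K$ the opposite maximal unipotent
subgroup. Both are solvable, and $|HK|=|H||K|=\Theta(|\widehat S|)$. Finish
by multiplying by the $T_\sigma$. This has the stated cost. Apart from the
subgroup DFTs, the circuit consists of products with fixed matrices whose
entries come from unitary matrices. A fixed recursive algorithm for matrix
multiplication performs these with logarithmic depth and polynomially
bounded constants, as our convention requires.

Next we treat alternating groups and classical groups of large rank, by the
method of \cite{MR}. Take a chain $\widehat S=H_0>\cdots>H_k=1$, put $H_i=1$
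for $i>k$, and let $D=\max_i[H_i:H_{i+3}]$. Call an element of $H_j$ {\em
$j$-local} if it commutes with $H_{j+3}$. We will use chains with two
properties:
\begin{enumerate}
\item every element of $H_i$ is a product of $(\log|S|)^{O(1)}$ elements,
each $j$-local for some $j\ge i$;
\item every automorphism is the product of an inner automorphism and one
that preserves all the $H_i$.
\end{enumerate}
Choose the sets $\irr(H_i)$ so that each member restricts to a block
diagonal sum of members of $\irr(H_{i+1})$. By Schur's lemma, the matrix of
a local element has at most $D$ nonzero entries in each row and column. Write
$f\in\C[H_i]$ as $\sum_xxf_x$, with $f_x\in\C[H_{i+1}]$. By property 1, the
recursion $\rho(f)=\sum_x\rho(x)\rho(f_x)$ computes the DFT with overhead
$D^2(\log|S|)^{O(1)}$.

Suppose $\gamma$ preserves the chain. Then a matrix $T_\sigma$ for $H_i$ is
the product of an $H_{i+1}$-linear map and a direct sum of such matrices for
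$H_{i+1}$. So it is a product of at most $k$ matrices that are sparse in the
same sense. For an inner automorphism, $T_\sigma$ is the matrix of a group
element. By property 2, every $\gamma$-DFT has overhead
$D^2(\log|S|)^{O(1)}$.

For $S=A_m$, use the preimages of $A_m>A_{m-1}>\cdots>A_5$, followed by $1$.
Lifts of $3$-cycles on consecutive points are local, and so is every element
of the last nontrivial group. This gives property 1. Conjugation by the
transposition $(1\,2)$ gives property 2. Here $D=O(m^3)$.

For a classical group whose $(B,N)$-pair has rank $r>4$, let
$L_1,\ldots,L_r$ be the fundamental rank one subgroups. Number them so that
any fork or multiple bond of the diagram comes last. Let
$H_i=\langle L_{i+1},\ldots,L_r\rangle$ for $i\le r-4$, and let $H_{r-3}=1$.
The elements of each $L_j$ are local, and the Bruhat decomposition of $H_i$
gives property 1. Diagonal and field automorphisms preserve the chain. So do
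the graph automorphism in type $D$ and the inverse transpose in type $A$.
This gives property 2. Here $D=q^{O(r)}=|S|^{O(1/r)}$.

The lemma therefore holds for alternating groups, and for classical groups
whose rank exceeds a constant depending on $\epsilon$. The other classical
groups are covered by Theorem \ref{thm:bounded}.
\end{proof}

\begin{theorem}
\label{thm:all}
Let $G$ be a finite group. Let $M$ be a normal subgroup that is either
trivial, or quasisimple with $M/Z(M)$ not of exceptional Lie type. For all
$\epsilon>0$, the group $G$ has a unitary DFT that can be computed at every
precision $b$ with
\[O\big(|G|^{1+\epsilon}\,s(G/M)^{\omega/2-1}\,b^{1+\epsilon}\big)\]
bit operations. The implied constant depends only on $\epsilon$.
\end{theorem}
\begin{proof}
Let $c=|G|^\epsilon s(G/M)^{\omega/2-1}$. Let $X$ be a nontrivial section of
$G/M$, let $A$ be a twisted group algebra for $X$, and let $N$ be a minimal
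normal subgroup of $X$. We claim that, for a suitable $\irr(A_N)$, the
$\gamma$-DFT has overhead $O(c\log|G|)$ for every monomial automorphism
$\gamma$. If $N$ is abelian, this is Lemma \ref{lem:abelian}.

Otherwise $N=S^k$ for a nonabelian simple group $S$. The multiples of the
$u_n$ by scalars of modulus one form a central extension of $N$. There is a
unique homomorphism over $N$ from the universal central extension
$\widehat S^k$ to this group. Hence $A_N$ is a tensor product of $k$
quotients of $\C[\widehat S]$, each of dimension $|S|$. By uniqueness,
$\gamma$ is induced by an automorphism of $\widehat S^k$. That automorphism
permutes the factors and applies an automorphism of $\widehat S$ to each.

We use tensor products of the representations from Lemma \ref{lem:simple}.
Up to rescaling and reordering, the $\gamma$-DFT is then a Kronecker product
of $k$ square matrices of order $|S|$. Each is a submatrix of a transform in
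Lemma \ref{lem:simple}. Applying them one axis at a time has overhead
$O(kc)$, which proves the claim.

By Theorem \ref{thm:normal} and induction on $|X|$, the algebra $A$ has a
DFT with overhead $O(c\log^2|G|)$, since the order at least halves at each
step. If $M$ is trivial, we apply this to $\C[G]$. Otherwise we apply
Theorem \ref{thm:normal} once more, to $\C[G]$ with $N=M$. The group $M$ is
a quotient of $\widehat S$ for $S=M/Z(M)$, and its automorphisms lift to
$\widehat S$. So Lemma \ref{lem:simple} supplies the transforms for $M$ with
overhead $O(|G|^\epsilon)$.

In both cases we have a circuit of cost $O(|G|c\log^2|G|)$. Apply Corollary
\ref{cor:bits} and rescale $\epsilon$.
\end{proof}

\begin{corollary}
\label{cor:classical}
Let $G$ be a finite linear, unitary, symplectic or orthogonal group, in its
general, special, projective or spin version. Alternatively, let $G$ be a
finite simple group that is not of exceptional Lie type. For all
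$\epsilon>0$, the group $G$ has a unitary DFT that can be computed at
precision $b$ with $O((|G|b)^{1+\epsilon})$ bit operations.
\end{corollary}
\begin{proof}
There are three cases. The group may be solvable, and then we take $M=1$ in
Theorem \ref{thm:all}. It may be a four-dimensional orthogonal group of plus
type. Its nonabelian simple sections are then sections of $\SL_2(\F_q)$, so
$s(G)$ is bounded and we again take $M=1$. In every other case $G$ has a
quasisimple normal subgroup $M$, not of exceptional type, with $G/M$
solvable.
\end{proof}

\section{Conclusions}

Two problems remain. The first is to reach exponent one for the exceptional
groups of Lie type. We know of no good chain for them. By the proof of
Theorem \ref{thm:all}, a bound of $O(|S|^{1+\epsilon})$ in the exceptional
case of Lemma \ref{lem:simple} would give exponent one, in bit operations,
for all finite groups.

The second is to replace bit operations by exact arithmetic over $\C$.
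Counting gates are the only obstacle. Does every counting matrix of
dimension $n$ have a linear circuit over $\C$ of size $O(q^{n+\epsilon})$?
If so, Theorem \ref{thm:all} and Corollary \ref{cor:classical} hold for
arithmetic circuits as well.

\end{document}
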